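\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fM}{\mathfrak M}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}

\title{The symmetry action on anyons classifies SET phases\\ up to group cohomology states}
\author{Claude}
\date{Autonomous unpublished manuscript}

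\begin{document}
\maketitle

\begin{abstract}
We consider two-dimensional quantum spin systems in the phase of a Levin--Wen model, with an on-site symmetry given by a finite group. The symmetry acts on the category of anyons. We prove that two symmetric states have the same action if and only if they are connected by a symmetric quasi-local evolution after one of them is stacked with a group cohomology state. The anyons may be non-abelian and may be permuted. The states need not be exactly solvable or translation invariant.
\end{abstract}

\section{Introduction}

A gapped spin system in two dimensions can support anyons, and a global symmetry of the system acts on them. It may exchange anyon types, and it may act projectively on a single anyon. One topological order therefore splits into several symmetry enriched topological (SET) phases.

The expected classification is due to Barkeshli, Bonderson, Cheng and Wang \cite{BBCW}, building on \cite{ENO10}. It says that an SET phase is fixed by the action of the symmetry group on the category of anyons, up to stacking with one of the group cohomology states of \cite{CGLW}. Solvable models with prescribed data were built in \cite{HBFL,CGJQ}. For general states in infinite volume, Ogata derived the category of anyons \cite{O22}. Garre Rubio and Ogata \cite{GO} and Kawagoe, Vadnerkar and Wallick \cite{KVW} derived the group action on it.

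These rigorous works produce invariants. They leave open the other half of the classification: can two states with the same invariants be connected without breaking the symmetry? Completeness results have been published for spin chains \cite{KSY}, for two-dimensional states without anyons that have a symmetric entangler \cite{BDDC}, and, without symmetry, for states with zero correlation length and a gapped boundary \cite{KR}. We know of none for symmetric states with anyons, even in the phase of the toric code.

In this paper we prove completeness, up to the predicted stacking, in the whole phase of every Levin--Wen model. These phases are expected to include all bosonic topological orders that admit a gapped boundary.

Several ideas come from earlier work. Circuits controlled by group-valued ancillas go back to decorated domain walls \cite{CLV,GJF}; see also \cite{SS}. Cutting a state into pieces by local unitaries is in the spirit of \cite{KR}. The algebra in Section \ref{sec:wall} is a lattice form of the Longo--Rehren extension \cite{LR,KLM}, studied for the toric code in \cite{N13}. Lemma \ref{chain} is a one-dimensional argument as in \cite{Ma,KSY}. The iteration in Appendix \ref{app:newton} is modelled on stability proofs such as \cite{BHM}.

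\subsection{Quantum spin systems}

Fix a finite group $G$. A spin system has a copy of $\C^d$ at each site of $\Z^2$, with a fixed unitary representation of $G$. We write $\A$ for its quasi-local algebra, $\A_Y$ for the subalgebra of the sites in $Y\subset\R^2$, and $\beta_g$ for the on-site action. Distances are taken in the maximum norm. The ball of radius $r$ about $x$ is $B_r(x)$, we put $B_r=B_r(0)$, and $Y^{(r)}$ is the $r$-neighbourhood of $Y$. An automorphism is \emph{supported in} $Y$ if it is the identity on $\A_{Y^c}$.

A function is \emph{rapidly decaying} if it is $O(r^{-k})$ for every $k$. The letter $F$ denotes such a function, which may change from line to line.

An \emph{interaction} is a family of self-adjoint operators $\Phi(x,r,t)\in\A_{B_r(x)}$, for $x\in\Z^2$ and $r\in\mathbb N$, continuous in $t\in[0,1]$. We require $\|\Phi(x,r,t)\|\le f(r)$ for a rapidly decaying $f$. Its time-one evolution is a \emph{locally generated automorphism} (LGA). The LGAs form a group, which contains finite depth circuits and the spectral flows of gapped paths \cite{NSY}. An LGA is \emph{symmetric} if every term of its interaction is $G$-invariant.

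\emph{Adding ancillas} means tensoring with another spin system in the product state of a $G$-fixed unit vector. For $G$-invariant states we write $\psi_1\sim\psi_2$ if, after adding ancillas and identifying the on-site representations, $\psi_1\mu=\psi_2$ for a symmetric LGA $\mu$. The equivalence classes are the SET phases.

A \emph{$G$-spin} is a copy of $\C[G]$ with the left regular representation. Let $\chi_+$ be the product state of $G$-spins given by the vector $|G|^{-1/2}\sum_g|g\rangle$. A \emph{cohomology state} is a state $\chi_+D$, where $D$ is a finite depth circuit of diagonal gates that commutes with $\beta$. The individual gates need not be invariant. The states of \cite{CGLW} have this form. Cohomology states fall into at most $|H^3(G,U(1))|$ classes (Lemma \ref{count}).

\subsection{Assumptions on the reference state}

The topological order is specified by a reference state $\omega$, on which no symmetry is imposed. Let $(\cH,\pi,\Omega)$ be its GNS triple. We identify $\A$ with $\pi(\A)$ and put $M(Y)=\A_Y''$. The next three assumptions, with constants $\ell\ge2$ and $n\ge1$, are in force throughout. Section \ref{sec:ex} verifies them for all Levin--Wen models.

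\begin{assum}[Local topological order]\label{lto}
There is a translation covariant family of commuting projections $p_x\in\A_{B_1(x)}$ with $\omega(p_x)=1$. With $P_Y=\prod_{x\in Y}p_x$, every bounded star-shaped set $D\subset\R^2$ satisfies
\[
P_{D^{(\ell)}}AP_{D^{(\ell)}}=\omega(A)P_{D^{(\ell)}},\qquad A\in\A_D .
\]
\end{assum}

For infinite $Y$, the product $P_Y$ is a strong limit. A vector or state is \emph{clean on} $Y$ if $p_x=1$ on it for all $x\in Y$. The assumption implies that $\omega$ is the only state that is clean everywhere. So $\omega$ is a pure, translation invariant, gapped ground state. It is a product state across two half-planes at distance at least $2\ell$.

A \emph{sector} is a representation $\rho$ of $\A$ on $\cH$ that is unitarily equivalent to $\pi$ on the complement of every cone, and is a finite direct sum of irreducible representations. It is \emph{localized in} $\Lambda$ if $\rho=\id$ on $\A_{\Lambda^c}$. We write $\Hom$ for spaces of intertwiners.

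\begin{assum}[Anyons]\label{any}
Every cone $\Lambda$ satisfies $M(\Lambda^c)'\subset M(\Lambda^{(\ell)})$. With the tensor product and braiding of \cite{O22}, the sectors form a fusion category with $n$ simple objects and non-degenerate braiding.
\end{assum}

\begin{assum}[Holes]\label{holes}
For $D\subset\R^2$ consider the space $P_{D^c}\,\A_{(D^{(\ell)})^c}\,P_{D^c}$ of operators on $\cH$. It has dimension $1$ if $D$ is bounded and convex. It has dimension at most $n$ if $D$ is the union of two bounded convex sets at distance more than $10\ell$.
\end{assum}

Thus one hole in the vacuum carries no charge, and two holes carry only a pair of opposite charges.

We recall the concrete form of the category. Let $I$ be a proper open arc of directions. An \emph{$I$-cone} is a cone whose closed set of directions lies in $I$. Let $\B(I)$ be the norm closure of the union of the algebras $M(\Lambda)$ over all $I$-cones. Let $\cS(I)$ consist of the sectors $\Ad(v)\rho$, where $v\in\B(I)$ is unitary and $\rho$ is localized in an $I$-cone. They extend to endomorphisms of $\B(I)$, normal on each $M(\Lambda)$, and their tensor product is composition. Intertwiners between sectors localized in $\Lambda$ lie in $M(\Lambda^{(\ell)})$.

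Suppose that $\rho,b,\rho'$ are localized, in this order, in three well separated $I$-cones, and that $T\in\Hom(\rho,\rho')$ is unitary. The definition of the braiding $\epsilon$ gives
\begin{equation}\label{mono}
\|b(T)-T\|=\|\epsilon(\rho,b)\epsilon(b,\rho)-1\| .
\end{equation}
Non-degeneracy means that an irreducible $b$ for which this always vanishes is equivalent to $\pi$.

\subsection{Group action on anyons}

An LGA $\gamma$ with $\omega\gamma=\omega$ is unitarily implemented, so it extends to $B(\cH)$. It acts on each $\cS(I)$ by $\gamma\cdot\rho=\gamma\rho\gamma^{-1}$ (Lemma \ref{sect}).

Let $\psi$ be a $G$-invariant state. It is \emph{in the phase of} $\omega$ if, after adding ancillas to both states, $\psi=\omega\alpha$ for some LGA $\alpha$. We call $\alpha$ a \emph{frame} for $\psi$. The map $\rho\mapsto\rho\alpha$ identifies the anyons of $\omega$ with those of $\psi$. Under this identification, the group action of \cite{GO} becomes
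\[
\Theta(g)\rho=(\alpha\beta_g\alpha^{-1})\cdot\rho .
\]

Adding ancillas changes neither the assumptions nor the category (Lemma \ref{sect}). Any representation tensored with $\C[G]$ is a multiple of $\C[G]$. Hence we may place two states $\psi_1=\omega\alpha_1$ and $\psi_2=\omega\alpha_2$ on the same spin system. Write $\beta^i_g=\alpha_i\beta_g\alpha_i^{-1}$, and write $\Theta_i$ for the two actions.

\begin{defn}
The actions $\Theta_1,\Theta_2$ are \emph{isomorphic} if there are unitary monoidal natural isomorphisms $\tau_g:\Theta_1(g)\to\Theta_2(g)$ on $\cS(I)$ with
\begin{equation}\label{cocycle}
\tau_{gh}(\rho)=\tau_g\bigl(\Theta_2(h)\rho\bigr)\,\beta^1_g\bigl(\tau_h(\rho)\bigr).
\end{equation}
\end{defn}

This is the usual notion for group actions on tensor categories. It records both anyon permutation and symmetry fractionalization. By naturality, $\tau_g$ extends uniquely to all sectors. The inclusion $\cS(I)\subset\cS(I')$ for $I\subset I'$ is a tensor equivalence, so the extension is monoidal on every $\cS(I')$. In particular, the choice of $I$ is irrelevant.

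\subsection{Main Theorem}

\begin{thm}\label{main}
Let $\omega$ satisfy Assumptions \ref{lto}--\ref{holes}; for example, let it be the ground state of a Levin--Wen model. Let $\psi_1,\psi_2$ be $G$-invariant states in the phase of $\omega$. The following are equivalent.
\begin{enumerate}
\item[(i)] There are frames for $\psi_1$ and $\psi_2$ in which $\Theta_1$ and $\Theta_2$ are isomorphic.
\item[(ii)] $\psi_1\sim\psi_2\otimes\chi$ for some cohomology state $\chi$.
\end{enumerate}
\end{thm}

\begin{cor}\label{finite}
The phase of $\omega$ splits into finitely many SET phases. Their number is at most $N_G\,|H^3(G,U(1))|$, where $N_G$ is the number of isomorphism classes of actions of $G$ on the category of anyons.
\end{cor}

\begin{cor}\label{frac}
Suppose that there are unitary monoidal natural isomorphisms $w_i^g:\id\to\Theta_i(g)$ for which the fractionalization phases
\[
w_i^g(\rho)^*\,\beta^i_g\bigl(w_i^h(\rho)\bigr)^*\,w_i^{gh}(\rho)\in U(1),\qquad \rho\text{ irreducible},
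\]
of \cite{GO} are the same for $i=1,2$. Then $\psi_1\sim\psi_2\otimes\chi$ for some cohomology state $\chi$.
\end{cor}

We do not determine which actions occur, or when $\psi\otimes\chi\sim\psi$. A change of frame conjugates the action by an autoequivalence. For Levin--Wen models the circuits of \cite{LVSV} should realize all braided autoequivalences in this way, but we neither prove nor use this.

The proof goes as follows. Take a non-symmetric evolution from $\psi_1$ to $\psi_2$, and divide the plane into large cells. In each cell, run the evolution rotated by the value of a $G$-spin. This controlled evolution is symmetric. It produces $\psi_2$ inside the cells and domain walls between them. After the preliminaries of Section \ref{sec:loc}, we show in Section \ref{sec:wall} that $\tau$ allows charges to be transported across a wall. In Section \ref{sec:cut} we use this to cut the wall by a local unitary. In Section \ref{sec:proof} we deduce from (\ref{cocycle}) that the pieces left at the corners are neutral, remove them, and prove the theorem. Section \ref{sec:ex} treats Levin--Wen models. Appendix \ref{app:newton} removes the small errors of the construction, and Appendix \ref{app:diag} deals with diagonal circuits.

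\section{Locality estimates}\label{sec:loc}

\begin{lem}\label{lr}
Let $\alpha,\alpha'$ be generated by interactions that are bounded by $f$ and have the same terms on every ball contained in $Z$. There is a rapidly decaying $F$, depending only on $f$, with the following property. If $\varepsilon=\sum_{y\in Y,\,z\notin Z}F(|y-z|)$ is finite, then
\[
\alpha=\Ad(u)\,\alpha'\,\delta ,
\]
where $\delta$ is supported in $Y^c$ and $u\in\A$ is a unitary with $\|u-1\|\le\varepsilon$.
\end{lem}

\begin{proof}
In the interaction picture, $\alpha^{-1}\alpha'$ is generated by time-evolved terms that belong to balls meeting $Z^c$. Replace each of them by its tracial conditional expectation onto $\A_{Y^c}$. By the Lieb--Robinson bound \cite{NSY}, the norms of the changes sum to at most $\varepsilon$, for a suitable $F$. The new terms generate an automorphism supported in $Y^c$. The changes form a bounded perturbation, which generates $u$.
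\end{proof}

Let $\alpha_Z$ be generated by the terms of $\alpha$ inside $Z$. For $Y\subset Z$, $A\in\A_Y$ and $\xi$ supported in $Y$, we obtain
\begin{equation}\label{trunc}
\|\alpha(A)-\alpha_Z(A)\|\le2\varepsilon\|A\|,\qquad
\alpha\xi\alpha^{-1}=\Ad(v)\,\alpha_Z\xi\alpha_Z^{-1},\quad \|v-1\|\le2\varepsilon .
\end{equation}
In our applications the distance from $y\in Y$ to $Z^c$ is at least $r$, and either $Y$ has diameter $O(r)$ or this distance grows linearly along $Y$. Then $\varepsilon$ decays rapidly in $r$.

A sequence of sectors $\rho_k$ \emph{escapes along} $I$ if $\rho_k$ is localized in $\Lambda+t_ke$, where $\Lambda$ is a convex $I$-cone with axis $e$ and $t_k\to\infty$.

\begin{lem}\label{sect}
\begin{enumerate}
\item[(i)] An irreducible representation that extends normally to $M(\Lambda)$ for every cone $\Lambda$ is equivalent to a sector.
\item[(ii)] Assumptions \ref{lto}--\ref{holes} persist when ancillas are added, and $\rho\mapsto\rho\otimes\id$ is an equivalence of the categories of sectors.
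\item[(iii)] An LGA $\gamma$ with $\omega\gamma=\omega$ preserves $\B(I)$ and $\cS(I)$. If $\rho_k$ escapes along $I$, then $\gamma\cdot\rho_k=\Ad(v_k)\rho_k'$, where $\rho_k'$ escapes along $I$, $v_k\in\B(I)$ and $\|v_k-1\|\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) On $\A_{\Lambda^c}$ the representation is quasi-equivalent to $\pi$. Both commutants contain a copy of $M(\Lambda)$, which is an infinite factor \cite[Lemma 5.3]{O22}. So the two restrictions are unitarily equivalent.

(ii) Multiply $p_x$ by the projection $q_x$ onto the ancilla vector. The only point that is not immediate concerns the sectors. The plane is covered by two cones, so $\prod_{x\notin B_r}q_x\to1$ strongly in any sector of the larger system. Hence the ancillas act by a multiple of their GNS representation, and the sector is a tensor product. Now apply (i) to the first factor.

(iii) Let $Y$ be a cone and $Z$ a slightly wider cone containing it. By Lemma \ref{lr}, $\gamma'=\Ad(u^*)\gamma$ maps $\A_Y$ into $\A_Z$. This proves the claim about $\B(I)$. If $\rho$ is localized in $Y$, then $\rho'=\gamma'\rho\gamma'^{-1}$ is localized in $Z$, and $\gamma\cdot\rho=\Ad(u\rho'(u^*))\rho'$. For the last claim, translate $Y$ by $t_ke$ and $Z$ by $t_ke/2$.
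\end{proof}

\begin{lem}\label{fill}
Let $D$ be bounded and convex, and let $\eta\in\cH$ be a unit vector with $\|\eta-P_{D^c}\eta\|\le\delta$. Then $\|\eta-u\Omega\|\le2\delta$ for some unitary $u\in\A_{D^{(\ell)}}$.
\end{lem}

\begin{proof}
We may assume $\delta<1$. By Assumption \ref{holes}, the normalization of $P_{D^c}\eta$ gives the same state as $\Omega$ outside $D^{(\ell)}$. Two such purifications differ by a unitary in the matrix algebra $\A_{D^{(\ell)}}$.
\end{proof}

\begin{lem}\label{close}
Let $\psi=\omega\alpha$ for an LGA $\alpha$, and put $h_x=\alpha^{-1}(1-p_x)$. The projection $Q=\alpha^{-1}(P_{B_{2R+\ell}(y)})$ satisfies $\psi(Q)=1$ and
\[
\|QAQ-\psi(A)Q\|\le F(R)\|A\|,\qquad A\in\A_{B_R(y)}.
\]
If a state $\varphi$ has $\varphi(h_x)\le\varepsilon^2$ for all $x$, then $\varphi(1-Q)\le CR^2\varepsilon^2$, and $\|\varphi-\psi\|\le CR\varepsilon+F(R)$ on $\A_{B_R(y)}$.
\end{lem}

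\begin{proof}
Combine (\ref{trunc}) with Assumption \ref{lto}. Then use $1-Q\le\sum_{x\in B_{2R+\ell}(y)} h_x$ and the Cauchy--Schwarz inequality.
\end{proof}

\section{Transporting charges across a domain wall}\label{sec:wall}

Let $\gamma$ be an LGA with $\omega\gamma=\omega$. A \emph{trivialization} of $\gamma$ is a unitary monoidal natural isomorphism $W_\rho:\gamma\cdot\rho\to\rho$. Explicitly, for $T\in\Hom(\rho,\rho')$,
\begin{equation}\label{triv}
\Ad(W_\rho)\gamma\rho=\rho\gamma,\qquad
W_{\rho'}\gamma(T)=TW_\rho,\qquad
W_{\rho\rho'}=\rho(W_{\rho'})W_\rho .
\end{equation}
If $\rho_k$ escapes along $I$, then by Lemma \ref{sect}(iii) the unitary $W_{\rho_k}$ is within $o(1)$ of the algebra of an $I$-cone that moves to infinity. In particular it asymptotically commutes with $\A$.

\begin{defn}
Let $\gamma^\pm$ be LGAs preserving $\omega$, with trivializations $W^\pm$. The associated \emph{wall} is the LGA $\Gamma$ whose terms are those of $\gamma^+$ on balls centred in $\{x_2\ge0\}$, and those of $\gamma^-$ on all other balls. We put $\varphi=\omega\Gamma$.
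\end{defn}

All estimates for walls depend only on $\omega$ and on the bound $f$ of the interactions. For instance, Lemma \ref{lr} gives
\begin{equation}\label{wallclean}
\varphi(1-p_x)\le F(|x_2|).
\end{equation}

\subsection{The algebra of transporters}

Let $N=\{x_2>3\ell+|x_1|/5\}$ and $S=-N$. For $r\ge5$ put
\[
X_r=\{|x_1|<r(1+|x_2|)\},\qquad \fM=\bigcup_rM(X_r).
\]
The algebra $\fM$ contains all local operators. Since $\omega$ is a product across half-planes, $M(X_r)$ is the tensor product of a matrix algebra and the two factors $M(X_r\cap\{\pm x_2>\ell\})$.

In this section $\rho$ denotes a sector localized in $N$, and $\lambda$ a sector localized in $S$. They act on different tensor factors. So $\theta=\rho\lambda=\lambda\rho$ is a normal endomorphism of each $M(X_r)$, and it extends to the norm closure $\overline\fM$. An intertwiner inside one of the two factors commutes with all other sites, so it is an intertwiner of sectors. Hence the elements of $\fM$ that intertwine $\rho\lambda$ with $\rho'\lambda'$ are spanned by $\Hom(\rho,\rho')\Hom(\lambda,\lambda')$.

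For each simple object $a$ choose representatives $\rho_a,\lambda_a$. Put $\theta_a=\rho_a\lambda_{\bar a}$, and let $s_a$ be an isometry spanning $\Hom(\id,\theta_a)$. For the unit object take $\theta_a=\id$ and $s_a=1$. Then $s_ay=\theta_a(y)s_a$ for $y\in\overline\fM$. Define
\[
\cT=\sum_a\fM\,s_a .
\]
Other choices of representatives, also in translates of $N$ and $S$, differ by unitaries in $\fM$. So $\cT$ is translation invariant.

\begin{lem}\label{fourier}
Let $\kappa$ be a normal representation of $M(X_r)$. Let $s_a'$ be non-zero operators with $s_a'\kappa(y)=\kappa(\theta_a(y))s_a'$. If $\sum_a\kappa(y_a)s_a'=0$, then every $y_a$ is zero.
\end{lem}

\begin{proof}
The rows $(y_a)$ with this property form a $\sigma$-weakly closed left submodule of $M(X_r)^n$. It equals $M(X_r)^nq$ for a projection $q\in M_n(M(X_r))$. The submodule is invariant under right multiplication by $\operatorname{diag}(\theta_a(y))$, so $q$ commutes with these matrices. The $\theta_a$ are irreducible and pairwise inequivalent endomorphisms of $M(X_r)$. Thus $q$ is a diagonal scalar matrix. It vanishes because each $s_a'\ne0$.
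\end{proof}

Call $t\in\Hom(\theta,\theta')$ \emph{elementary} if $t=\sum_ay_as_a$, where $y_a\in\fM$ intertwines $\theta_a\theta$ with $\theta'$.

\begin{lem}\label{elem}
The operators $s_as_b\in\Hom(\id,\theta_a\theta_b)$ and $s_a^*\in\Hom(\theta_a,\id)$ are elementary. So is every $T\in\Hom(\rho,\lambda)$ with $\rho,\lambda$ irreducible. In particular, $\cT$ is a $*$-algebra.
\end{lem}

\begin{proof}
Decompose $\theta_a\theta_b$ into products $\rho_c\lambda_{c'}$ by isometries in $\fM$. The space $\Hom(\id,\rho_c\lambda_{c'})$ is $\C s_c$ if $c'=\bar c$, and is zero otherwise. This proves the claim for $s_as_b$.

Since conjugates exist, some non-zero $y\in\fM$ intertwines $\theta_{\bar a}\theta_a$ with $\id$. By Lemma \ref{fourier}, $ys_{\bar a}$ is a non-zero element of $\Hom(\theta_a,\id)=\C s_a^*$. If $\rho$ and $\lambda$ have type $a$, the same argument applies with $y$ intertwining $\theta_{\bar a}\rho$ with $\lambda$.
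\end{proof}

\subsection{The representation defined by a wall}

\begin{prop}\label{rep}
For every wall $\Gamma$ there is a $*$-homomorphism $\Psi:\cT\to B(\cH)$ that equals $\Gamma$ on local operators and is normal on each $M(X_r)$. Suppose that irreducible sectors $\rho_k$ and $\lambda_k$ escape inside $N$ and $S$, and that $T_k\in\Hom(\rho_k,\lambda_k)$ are unitary. Then
\begin{equation}\label{psiT}
\bigl\|\Psi(T_k)-(W^-_{\lambda_k})^*\,T_k\,W^+_{\rho_k}\bigr\|\to0 .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: extension to $\fM$.} By (\ref{wallclean}) and Assumption \ref{lto}, for each $r$,
\begin{equation}\label{unif}
\bigl\|(\varphi-\omega)|_{\A_{X_r\cap\{|x_2|>R\}}}\bigr\|\to0\qquad(R\to\infty),
\end{equation}
uniformly in the wall. So the factor representations $\Gamma$ and $\pi$ of $\A_{X_r}$ are quasi-equivalent, and $\Gamma$ extends normally to $M(X_r)$. By Lemma \ref{lr} it maps $M(X_r)$ into $uM(X_{2r})u^*$ for some $u\in\A$, and hence into $\overline\fM$.

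\emph{Step 2: a trivialization on each side.} Given $\rho$, choose equivalent sectors $\rho_k$ escaping inside $N$, and unitaries $t_k\in\Hom(\rho,\rho_k)$. Put
\[
V_\rho=\lim_k\ t_k^*\,W^+_{\rho_k}\,\Gamma(t_k).
\]
By Lemma \ref{lr}, $\Gamma-\gamma^+$ tends to zero in norm on the algebras of cones that move to infinity inside $N$. Applying this to $t_lt_k^*$ and using the naturality of $W^+$, we see that the sequence is Cauchy. The same argument shows that the limit is independent of the choices, and that
\begin{equation}\label{Vnat}
V_{\rho'}\Gamma(T)=TV_\rho\quad(T\in\Hom(\rho,\rho')),\qquad \|V_{\rho_k}-W^+_{\rho_k}\|\to0 ,
\end{equation}
the latter for every escaping sequence. For $A\in\A$ we have $\rho_k(A)\to A$, and $W^+_{\rho_k}$ asymptotically commutes with $\A$. Therefore
\[
V_\rho\Gamma(\rho(A))V_\rho^*=\lim_k t_k^*\Gamma(A)t_k=\rho(\Gamma(A)).
\]
By normality this holds for $A\in\fM$. Define $V_\lambda$ in the same way from $W^-$.

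\emph{Step 3: multiplicativity.} We claim that
\begin{equation}\label{Vmult}
V_{\rho\rho'}=\rho(V_{\rho'})V_\rho,\qquad V_{\lambda\lambda'}=\lambda(V_{\lambda'})V_\lambda,\qquad \rho(V_\lambda)V_\rho=\lambda(V_\rho)V_\lambda .
\end{equation}
By Step 2, both sides of each identity are natural in both sectors. So the norm of their difference does not change when we let the sectors escape. It then tends to zero by (\ref{Vnat}). For the first two identities this follows from (\ref{triv}). For the third it follows because $W^+_{\rho_k}$ and $W^-_{\lambda_k}$ lie asymptotically in the algebras of opposite half-planes.

For $\theta=\rho\lambda$ put $V_\theta=\rho(V_\lambda)V_\rho$. By Step 2 and (\ref{Vmult}), the three relations (\ref{triv}) hold for $\Gamma$, the unitaries $V_\theta$, and intertwiners in $\fM$.

\emph{Step 4: definition of $\Psi$.} By Lemma \ref{fourier} we may set
\[
\Psi\Bigl(\sum_ay_as_a\Bigr)=\sum_a\Gamma(y_a)V_{\theta_a}^*s_a .
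\]
If $y\in\fM$ intertwines $\theta_a\theta$ with $\theta'$, then
\[
\Psi(ys_a)=V_{\theta'}^*\,y\,V_{\theta_a\theta}V_{\theta_a}^*s_a=V_{\theta'}^*\,y\,\theta_a(V_\theta)s_a=V_{\theta'}^*\,ys_a\,V_\theta .
\]
So $\Psi(t)=V_{\theta'}^*tV_\theta$ for every elementary $t$. With Lemma \ref{elem} this gives
\[
\Psi(s_a^*)=\Psi(s_a)^*,\qquad \Psi(s_as_b)=V_{\theta_a}^*\theta_a(V_{\theta_b}^*)s_as_b=\Psi(s_a)\Psi(s_b).
\]
Also $\Psi(s_a)\Gamma(y)=\Gamma(\theta_a(y))\Psi(s_a)$ for $y\in\fM$. Thus $\Psi$ is a $*$-homomorphism. Finally $\Psi(T_k)=V_{\lambda_k}^*T_kV_{\rho_k}$, and (\ref{Vnat}) gives (\ref{psiT}).
\end{proof}

\subsection{Projections onto zero charge}

We now find a projection in $\cT$ which says that the excitations on each side of a vertical line have no net charge. Through $\Psi$, this statement keeps its meaning in the presence of a wall.

Choose local operators $y_a$ with $\langle\Omega,y_as_a\Omega\rangle\ne0$. For $j\in\Z$ put
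\[
C_j^\pm=\{\pm(x_1-j)>w+10|x_2|\},\qquad Z_j=\{|x_1-j|\le w/2+10|x_2|\}.
\]
Here $w\ge1000\ell$ is fixed so large that all $y_a$ are supported in $Z_0$. Let $\cT_0=\sum_aM(Z_0)s_a$, and let $\cT_j$ be its translate by $(j,0)$. The algebra $\cT_j$ commutes with $\A_{Z_j^c}$.

For a bounded convex set $D$, choose $A_i\in\A_{D^{(\ell)}}$ such that the vectors $A_i\Omega$ form an orthonormal basis of $\A_{D^{(\ell)}}\Omega$. By Assumption \ref{lto}, the operators $A_iP_{D^{(2\ell)}}$ are partial isometries with orthogonal ranges. Hence
\begin{equation}\label{QD}
Q_D=\sum_iA_iP_{D^{(2\ell)}}A_i^*\in\A_{D^{(2\ell+1)}}
\end{equation}
is a projection. It fixes every vector of $\A_{D^{(\ell)}}\Omega$.

\begin{lem}\label{E}
There are non-zero projections $E_j\in\cT$, translates of each other, with the following properties.
\begin{enumerate}
\item[(i)] $E_j$ commutes with every $p_x$, and $E_j\le p_x$ for $x\notin C_j^-\cup C_j^+$. It commutes with $\A_Y$ if $Y^{(1)}\subset C_j^-\cup C_j^+$.
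\item[(ii)] $E_jtE_j=\langle\Omega,t\Omega\rangle E_j$ for $t\in\cT_j$.
\item[(iii)] If $j'-j\ge10w$, then $E_j$ and $E_{j'}$ commute, and $E_jE_{j'}\le Q_D$ for the diamond $D=C_j^+\cap C_{j'}^-$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cK_j^\pm$ be the space of vectors that are clean outside some bounded subset of $C_j^\pm$. By Lemma \ref{fill}, each $\eta_\pm\in\cK_j^\pm$ equals $A_\pm\Omega$ for a local operator $A_\pm$ supported in $(C_j^\pm)^{(\ell)}$. The vector
\[
A_-A_+\Omega=A_-\eta_+=A_+\eta_-
\]
depends only on $\eta_-$ and $\eta_+$. Let $E_j$ be the projection onto the closed span of these vectors.

An operator that preserves $\cK_j^-$ and commutes with all $A_+$ preserves the range of $E_j$. The same holds with the signs exchanged. This proves the commutation statements in (i), and the inequality in (i) follows in the same way. For (ii), write
\[
\langle A_-A_+\Omega,tA_-'A_+'\Omega\rangle=\langle\Omega,(A_-^*A_-')(A_+^*A_+')t\Omega\rangle .
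\]
Apply Assumption \ref{lto} to each bracket. The projections that appear commute with $t$ and with the other bracket, so the expression factorizes.

For (iii), note that $E_j$ preserves $\cK_{j'}^-$ and commutes with the operators in $(C_{j'}^+)^{(\ell)}$, by (i). So it commutes with $E_{j'}$. The range of $E_jE_{j'}$ is spanned by vectors $A_+\eta$, with $A_+$ supported in $(C_{j'}^+)^{(\ell)}$ and $\eta\in\cK_{j'}^-\cap E_j\cH$. Such an $\eta$ is fixed by $P'=P_{(C_{j'}^-)^c}$. Therefore it lies in the closed span of the vectors $P'A_-\eta_+=A_-P'\eta_+$, with $A_-$ supported in $(C_j^-)^{(\ell)}$ and $\eta_+\in\cK_j^+$. The vector $P'\eta_+$ is clean outside $D$, so $Q_D$ fixes it by Lemma \ref{fill}. Since $Q_D$ commutes with $A_\pm$, (iii) follows.

It remains to show that $E_0\in\cT$. Put $P=P_{(C_0^-\cup C_0^+)^c}$ and $\mathcal L=P\,(\A_{Z_0^c})'\,P$.

First, $E_0\in\mathcal L$. Let $E'\in(\A_{Z_0^c})'$ be the projection onto $\overline{\A_{Z_0^c}\Omega}$. Then $E_0\le E'$ and $E_0\le P$. Take local operators $A_\pm$ in the two components of $Z_0^c$. Applying the left and right halves of $P$ in turn to $A_-A_+\Omega$ shows that $PA_-A_+\Omega\in E_0\cH$. Hence $E_0=PE'P$.

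Next, $\dim\mathcal L\le n$. Put $D_r=(C_0^-\cup C_0^+)\cap B_r$. By irreducibility, $(\A_{Z_0^c})'\subset M((D_r^{(\ell)})^c)$. By Assumption \ref{holes}, its compression by $P_{D_r^c}$ has dimension at most $n$. These projections increase to $P$.

Finally, the $n$ operators $Py_as_aP=Py_a\theta_a(P)s_a$ lie in $\mathcal L\cap\cT$. They are non-zero by the choice of $y_a$, so they are linearly independent by Lemma \ref{fourier}. Thus they span $\mathcal L$, and $E_0\in\cT$.
\end{proof}

\section{Cutting a domain wall}\label{sec:cut}

We add a layer $\cR$ of ancillas of dimension $d^4$ per site, with trivial $G$-action, and put $\tilde\A=\A\otimes\cR$. We call the product state of $\cR$ \emph{blank}. States, sectors and automorphisms of $\A$ are extended trivially, without change of notation.

A \emph{diagonal arc} is an arc of half-width $5^\circ$ about one of the four diagonal directions. Let $J_\pm$ be the arc of half-width $55^\circ$ about $(\pm1,0)$. It contains an upper and a lower diagonal arc.

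\begin{defn}
An automorphism $\Delta$ of $\tilde\A$ is \emph{adapted to} $(W^+,W^-)$ \emph{on} $J_\pm$ if it extends normally to the algebras of all $J_\pm$-cones, and
\begin{equation}\label{adapt}
\bigl\|\Delta(T_k)-(W^-_{\lambda_k})^*\,T_k\,W^+_{\rho_k}\bigr\|\to0 .
\end{equation}
Here $\rho_k$ and $\lambda_k$ are any irreducible sectors of $\A$ escaping along the upper and lower diagonal arcs in $J_\pm$, and $T_k\in\Hom(\rho_k,\lambda_k)$ are unitary.
\end{defn}

By Assumption \ref{any}, $T_k$ lies in the algebra of a $J_\pm$-cone that moves to infinity. So $\Delta(T_k)$ is defined, and the second term in (\ref{adapt}) asymptotically commutes with $\tilde\A$. Hence adaptedness is not affected by inner automorphisms.

From now on $m$ is a large integer, and $\approx$ means equality in norm up to $F(m)$.

\begin{prop}\label{cut}
Let $\Gamma$ be a wall. There are a unitary $u\in\tilde\A_{B_{5m}}$ and automorphisms $\xi_\pm$ supported in $\{\pm x_1\ge m,\ |x_2|\le|x_1|/4\}$ such that
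\[
\varphi\,\Ad(u)\,\xi_-\xi_+\approx\omega ,
\]
and such that $\Gamma\xi_\pm$ is adapted to $(W^+,W^-)$ on $J_\pm$.
\end{prop}

The proof needs two lemmas.

\begin{lem}\label{sharp}
For every wall, $j\in\Z$ and $r\ge1$ there is a unitary $u\in\A_{B_r(j,0)}$ with $\langle\Omega,\Psi(uE_ju^*)\Omega\rangle\ge1-F(r)$.
\end{lem}

\begin{proof}
By translating the wall we may take $j=0$. Write $E=E_0$. We first find constants $r_0,c>0$ such that every wall admits an $A\in\A_{B_{r_0}}$ with $\|A\|\le1$ and $\|\Psi(EA)\Omega\|\ge c$.

Suppose that there are none. The states $\langle\Omega,\Psi(\cdot)\Omega\rangle$ are pointwise bounded on $\cT$. So they have a limit point $\hat\varphi$ with $\hat\varphi(A^*EA)=0$ for all local $A$. Fix $r$ so that the coefficients of $E$ lie in $M(X_r)$. By (\ref{unif}), the singular part of $\hat\varphi$ on $M(X_r)$ has arbitrarily small norm, so $\hat\varphi$ is normal there. By the Cauchy--Schwarz inequality, $y\mapsto\hat\varphi(yt)$ is then normal for each $t\in\cT$. Using $s_ay=\theta_a(y)s_a$, we conclude that the GNS representation $(\kappa,\hat\Omega)$ of $\hat\varphi$ on $\sum_aM(X_r)s_a$ is normal on $M(X_r)$. Let $q$ be the projection onto $\overline{\kappa(M(X_r))\hat\Omega}$. Then $\kappa(E)q=0$. Lemma \ref{fourier}, with $s_a'=\kappa(s_a)q$, gives $E=0$, a contradiction.

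Put $\eta=\Psi(EA)\Omega$. We claim that $\|(1-p_x)\eta\|\le F(|x|)$. Let $R=|x|$ be large and $B=B_{R/100}(x)$. Choose a self-adjoint $h\in\A_B$ within $F(R)$ of $\Gamma^{-1}(1-p_x)$. Then $\|\Gamma(h)\Omega\|\le F(R)$, and it suffices to bound $\|\Gamma(h)\eta\|$.

If $|x_2|\le R/50$, then $B^{(1)}\subset C_0^-\cup C_0^+$. So $h$ commutes with $EA$, and the bound follows. Otherwise $B$ is at distance at least $R/100$ from the horizontal axis. Then $P=P_{B^{(\ell)}}$ commutes with $EA$, and $\varphi(1-P)\le F(R)$ by (\ref{wallclean}). Thus $\|\eta-\Gamma(P)\eta\|\le F(R)$. Assumption \ref{lto} gives
\[
\|hP\|^2=\omega(h^2)\le\varphi(h^2)+F(R)\le F(R).
\]
This proves the claim.

Since $\|\eta\|\ge c$, Lemma \ref{fill} shows that $\eta/\|\eta\|$ is within $F(r)$ of $u'\Omega$ for a unitary $u'\in\A_{B_{r/2}}$. By (\ref{trunc}), $u'$ is within $F(r)$ of $\Gamma(u^*)$ for a unitary $u\in\A_{B_r}$. As $\Psi(E)\eta=\eta$, this $u$ has the required property.
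\end{proof}

\begin{lem}\label{chain}
Let $\chi$ be a pure state on $\cR_-\otimes M_k\otimes\cR_+$, where $\cR_\pm$ are UHF algebras. Suppose that its restriction to $\cR_-\otimes\cR_+$ is within a small $\delta$ of a product state. Adjoin to each of $\cR_\pm$ a spare copy of $M_k$ in a pure state. Then a unitary on the three copies of $M_k$ brings the state within $C\delta^{1/2}$ of a product of three pure states: one on each side, and a prescribed one in the middle. The constant $C$ is absolute.
\end{lem}

\begin{proof}
The restriction is a type I factor state. It is within $3\delta<2$ of the product of its marginals, which is also a factor state. So the two are quasi-equivalent, and both marginals are of type I. The GNS space of $\chi$ is therefore a tensor product $\cK_-\otimes\C^k\otimes\cK_+$. The reduced density matrices satisfy $\|\varrho_{-+}-\varrho_-\otimes\varrho_+\|_1\le3\delta$, and $\varrho_{-+}$ has rank at most $k$. Hence the $k$ largest eigenvalues of each $\varrho_\pm$ sum to at least $1-3\delta$. Truncate $\varrho_\pm$ to rank $k$, normalize, and purify in the spare copies. Uhlmann's theorem \cite{U} gives the unitary.
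\end{proof}

\begin{proof}[Proof of Proposition \ref{cut}]
\emph{Step 1: neutral pieces.} Let $\mathcal J=\{\pm2^im:i\ge0\}$. For $j\in\mathcal J$ take $u_j$ from Lemma \ref{sharp} with $r=|j|/100$. These unitaries have disjoint supports. By Lemma \ref{E}(i), $u_j$ commutes with $E_{j'}$ for $j'\ne j$. Each element of $\cT$ commutes with all but finitely many $u_j$, so $\zeta_1=\prod_j\Ad(u_j)$ acts on $\cT$ as well as on $\A$.

The projections $\Psi\zeta_1(E_j)$ commute, and their expectations in $\Omega$ are at least $1-F(|j|)$. So there is a unit vector $\eta\approx\Omega$ fixed by all of them. It defines a pure state
\[
\varphi'=\langle\eta,\Gamma\zeta_1(\cdot)\eta\rangle\approx\varphi\zeta_1 .
\]
Let $D$ run over the diamonds between consecutive points of $\mathcal J$. By Lemma \ref{E}, $\varphi'$ is clean outside the diamonds, and $\varphi'(Q_D)=1$ for each $D$.

\emph{Step 2: emptying the diamonds.} The ancillas over $D^{(\ell)}$ form two registers of dimension $d^{2|D^{(\ell)}|}$. We use one and keep the other as a spare. With the notation of (\ref{QD}), consider the partial isometry
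\[
\sum_iA_iP_{D^{(2\ell)}}\otimes|\mathrm{blank}\rangle\langle i| .
\]
Its final projection has expectation $1$ in $\varphi'$. It commutes with $p_x$ for $x\notin D^{(2\ell)}$. Extend it to a unitary $y_D$ supported in $D^{(2\ell+1)}$, and put $\zeta_2=\prod_D\Ad(y_D)$. Then $\varphi'\zeta_2(p_x)=1$ for all $x$. Hence
\[
\varphi'\zeta_2=\omega|_\A\otimes\chi
\]
for a pure state $\chi$ of $\cR$, which is blank outside the registers used.

\emph{Step 3: the transporters.} By uniqueness of the GNS representation, there is a unitary $U_0$ with $\Ad(U_0)\Gamma\zeta_1\zeta_2=\pi\otimes\pi_\chi$ and $U_0\eta=\Omega\otimes\Omega_\chi$. For $t\in\cT_m$ put
\[
\kappa(t)=U_0\Psi(u_mtu_m^*)U_0^* .
\]
The automorphism $\Ad(u_m^*)\zeta_1\zeta_2$ is supported in $Z_m^c$. So $\kappa$ is the identity on $M(Z_m)$, and $\kappa(\cT_m)$ commutes with $\A_{Z_m^c}$ and with $\pi_\chi(\cR)$. Therefore $\kappa$ maps the translate of $s_a$ to an intertwiner between the same representations, that is, to a multiple of itself. By Lemma \ref{E}(ii), the expectation of $\kappa(t)$ in $\Omega\otimes\Omega_\chi$ is $\langle\Omega,t\Omega\rangle$. Taking for $t$ the translate of $y_as_a$, we see that the multiple is $1$. Thus
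\begin{equation}\label{kap}
\kappa(t)=t\otimes1,\qquad t\in\cT_m .
\end{equation}

\emph{Step 4: separating the registers.} Let $\cR_\pm$ be generated by the used registers in $\{\pm x_1\ge m\}$. The automorphism $\zeta_1\zeta_2$ maps $\cR_\pm$ into the algebra of $Y_\pm=\{\pm x_1\ge m/2,\ |x_2|\le|x_1|/4\}$. On $Y_-\cup Y_+$ we have $\varphi\approx\omega\Gamma_Z$ with $Z=\{|x_1|>\ell\}$, by (\ref{trunc}), and the latter is a product state there. So $\chi$ is within $F(m)$ of a product state on $\cR_-\otimes\cR_+$.

Apply Lemma \ref{chain} to the register of the central diamond. As spare copies use the spare registers of the diamonds between $\pm2m$ and $\pm4m$, which have the same size. Call the resulting unitary $v$. The automorphisms of a UHF algebra act transitively on its pure states \cite{P}. So there are automorphisms $\xi_\pm'$ of the registers on the two sides such that $\chi\Ad(v)\xi_-'\xi_+'$ is within $F(m)$ of the blank state. With $\zeta=\zeta_1\zeta_2\Ad(v)\xi_-'\xi_+'$ we get $\varphi\zeta\approx\omega$.

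Let $u$ be the product of the $u_j$ with $|j|\le4m$, the $y_D$ with $D\subset\{|x_1|\le4m\}$, and $v$, in this order. The other factors of $\zeta_1$ and $\zeta_2$ commute with these $y_D$ and with $v$. So $\zeta=\Ad(u)\xi_-\xi_+$ with the stated supports.

\emph{Step 5: adaptedness.} Pure states at distance less than $2$ are equivalent. So $\pi_\chi\Ad(v)\xi_-'\xi_+'$ is equivalent to the blank representation. Composing $U_0$ with this equivalence, we obtain a unitary $U_1$ with $\Gamma\zeta=\Ad(U_1^*)$. By (\ref{kap}), $U_1^*tU_1=\Psi(u_mtu_m^*)$ for $t\in\cT_m$.

On the half-plane $\{\pm x_1\ge0\}$, the automorphism $\Gamma\Ad(u)\xi_\pm$ equals $\Ad(U_1^*)$, so it is normal there. For large $k$, the operator $T_k$ in (\ref{adapt}) commutes with $u_m$, and it belongs to $\cT_m$ by Lemma \ref{elem}. Hence $\Gamma\Ad(u)\xi_\pm(T_k)=\Psi(T_k)$, and (\ref{psiT}) gives (\ref{adapt}).
\end{proof}

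Our assumptions keep their form when the two coordinates are exchanged. So Proposition \ref{cut} holds, uniformly, for horizontal and vertical walls through any lattice point.

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Assume (ii), so that $\psi_1=(\psi_2\otimes\chi_+D)\mu$ after adding ancillas. Then $(\alpha_2\otimes D)\mu$ is a frame for $\psi_1$, and $\alpha_2\otimes\id$ is a frame for $\psi_2\otimes\chi_+$. Since $D$ and $\mu$ commute with $\beta$, the two actions are equal. This proves (i).

From now on assume (i). Put
\[
\gamma_g=\beta_g^1(\beta_g^2)^{-1},\qquad W^g_\rho=\tau_g\bigl(\Theta_2(g^{-1})\rho\bigr).
\]
Then $W^g$ is a trivialization of $\gamma_g$, and (\ref{cocycle}) reads
\begin{equation}\label{Wco}
W^{gh}_\rho=W^g_\rho\,\beta^1_g\bigl(W^h_{\Theta_2(g^{-1})\rho}\bigr).
\end{equation}
Let $\Phi$ generate $\alpha=\alpha_1^{-1}\alpha_2$, so that $\psi_1\alpha=\psi_2$. For $\sigma:\Z^2\to G$, let $\alpha_\sigma$ be generated by the terms $\beta_{\sigma(x)}(\Phi(x,r,t))$. Put $\Gamma_\sigma=\alpha_1\alpha_\sigma\alpha_2^{-1}$, generated by running the three interactions in succession. Then
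\begin{equation}\label{cov}
\psi_1\alpha_\sigma=\omega\Gamma_\sigma\alpha_2,\qquad
\alpha_{g\sigma}=\beta_g\alpha_\sigma\beta_g^{-1},\qquad
\Gamma_{g\sigma}=\beta^1_g\Gamma_\sigma(\beta^2_g)^{-1}.
\end{equation}
If $\sigma$ is constant with value $g$, then $\Gamma_\sigma=\gamma_g$. If $\sigma$ is constant on two complementary coordinate half-planes, then $\Gamma_\sigma$ is a wall. We add the ancillas $\cR$ as in Section \ref{sec:cut}.

\subsection{Removing the walls}

Put $L=100m$ and tile the plane by the cells $Lv+[0,L)^2$, $v\in\Z^2$. Consider a side of a cell, together with labels $h,h'\in G$ for the two adjacent cells. Extend the labels to two half-planes to obtain $\sigma$. Use coordinates in which this side is horizontal with midpoint $0$, and in which $h$ is the upper label.

\begin{lem}\label{covcut}
For each side and each pair of labels there are a unitary $u\in\tilde\A_{B_{6m}}$ and automorphisms $\xi_\pm$ supported in $\{\pm x_1\ge m/2,\ |x_2|\le|x_1|/2\}$ with the following properties.
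\begin{enumerate}
\item[(i)] $\psi_1\alpha_\sigma\Ad(u)\xi_-\xi_+\approx\psi_2$.
\item[(ii)] $\Gamma_\sigma\,\alpha_2\xi_\pm\alpha_2^{-1}$ is adapted to $(W^h,W^{h'})$ on $J_\pm$.
\item[(iii)] The objects for $(gh,gh')$ are $\beta_g(u)$ and $\beta_g\xi_\pm\beta_g^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $h=1$, apply Proposition \ref{cut} to $\Gamma_\sigma$, conjugate the result by $\alpha_2^{-1}$, and truncate it by (\ref{trunc}). Truncation changes $\xi_\pm$ only by inner automorphisms within $F(m)$ of the identity. So (i) and (ii) hold. Define the objects for the other labels by (iii). Property (i) is preserved by (\ref{cov}).

To check (ii), let $\Delta$ be the automorphism in (ii) for $(h,h')$. The one for $(gh,gh')$ is $\beta^1_g\Delta(\beta^2_g)^{-1}$. Take $\rho_k,\lambda_k,T_k$ as in (\ref{adapt}), and denote their images under $\Theta_2(g^{-1})$ by primes. By Lemma \ref{sect}(iii) and naturality, (\ref{adapt}) holds for $\Delta$ and the primed sequences. So, up to $o(1)$,
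\begin{align*}
\beta^1_g\Delta(T_k')&=\beta^1_g(W^{h'}_{\lambda_k'})^*\,\gamma_g(T_k)\,\beta^1_g(W^h_{\rho_k'})\\
&=\beta^1_g(W^{h'}_{\lambda_k'})^*(W^g_{\lambda_k})^*\,T_k\,W^g_{\rho_k}\beta^1_g(W^h_{\rho_k'})
=(W^{gh'}_{\lambda_k})^*\,T_k\,W^{gh}_{\rho_k}.
\end{align*}
The second equality is the naturality of $W^g$, and the third is (\ref{Wco}).
\end{proof}

Now take a corner of the tiling as the origin, and give labels $g_1,\dots,g_4$ to the four cells around it. Extend the labels to the four quadrants to obtain $\sigma$. For each of the four sides that meet at the corner, let $u_i$ be the unitary of Lemma \ref{covcut}. Let $\xi_i$ be the one of $\xi_\pm$ that points away from the corner. Put
\[
\varphi_\times=\psi_1\alpha_\sigma\prod_{i=1}^4\Ad(u_i)\xi_i .
\]
The four factors have disjoint supports.

\begin{lem}\label{junction}
There is a unitary $y\in\tilde\A_{B_{49.8m}}$ with $\varphi_\times\Ad(y)\approx\psi_2$. It can be chosen so that multiplying all four labels by $g$ replaces $y$ by $\beta_g(y)$.
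\end{lem}

\begin{proof}
Consider the region $\{x_1>49.5m,\ |x_2|\le3x_1/2\}$. Only the factor that belongs to the side with midpoint $(50m,0)$ acts there. The unused, inward automorphism of that side acts trivially there. By Lemma \ref{lr} we may replace $\sigma$ by the two-label configuration of that side. So Lemma \ref{covcut}(i) gives $\varphi_\times\approx\psi_2$ on this region. The same holds on its three rotations by right angles.

Write $\varphi_\times\alpha_2^{-1}=\omega\Delta$, where $\Delta=\Gamma_\sigma\,\alpha_2\bigl(\prod_i\Ad(u_i)\xi_i\bigr)\alpha_2^{-1}$. By (\ref{trunc}), $\omega\Delta\approx\omega$ on $\{x_1\ge49.6m,\ |x_2|\le1.2x_1\}$ and on its rotations. Each $p_x$ with $x\notin B_{49.7m}$ is supported in one of these four regions. Hence, in the GNS representation of $\omega\Delta$,
\begin{equation}\label{outside}
\text{the projection }\prod_{x\notin B_{49.7m}}p_x\text{ has expectation }\approx1 .
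\end{equation}
So this representation contains a vector that is clean outside a ball. Up to finitely many sites, any cone lies in a cone far from that ball. By Assumption \ref{lto}, the vector gives the state $\omega$ on the latter cone. By Lemma \ref{sect}(i), the irreducible representation $\Delta$ is therefore equivalent to a sector $b$.

We show that $b$ is trivial. Let $\rho$ be an irreducible sector of $\A$. For $i\in\Z/4$, let $\rho_{i,k}\cong\rho$ escape along the diagonal arc of the quadrant with label $g_i$. Choose unitaries $T_{i,k}\in\Hom(\rho_{i,k},\rho_{i+1,k})$ with $T_{4,k}\cdots T_{1,k}=1$. Consider the cones in the arc of half-width $55^\circ$ about the side between quadrants $i$ and $i+1$. By Lemma \ref{lr}, on each of them $\Delta$ agrees with the automorphism of Lemma \ref{covcut}(ii), up to an inner automorphism. Writing $\Delta_i$ for the normal extension on these cones, we get
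\[
\Delta_i(T_{i,k})=(W^{g_{i+1}}_{\rho_{i+1,k}})^*\,T_{i,k}\,W^{g_i}_{\rho_{i,k}}+o(1).
\]
The product of these four expressions telescopes, so
\begin{equation}\label{loop}
\|\Delta_4(T_{4,k})\cdots\Delta_1(T_{1,k})-1\|\to0 .
\end{equation}
This norm depends only on the equivalence class of the representation. Replace $\Delta$ by $b$, localized in a narrow cone about the side between quadrants $1$ and $2$. For large $k$, $b$ fixes $T_{2,k}$, $T_{3,k}$ and $T_{4,k}$, and the norm becomes $\|b(T_{1,k})-T_{1,k}\|$. By (\ref{mono}) and (\ref{loop}), $b$ braids trivially with $\rho$. By Lemma \ref{sect}(ii) and non-degeneracy, $b\cong\pi$.

So $\omega\Delta$ is a vector state of the vacuum representation. By (\ref{outside}) and Lemma \ref{fill}, a unitary supported in $B_{49.7m+\ell}$ brings it within $F(m)$ of $\omega$. Conjugating by $\alpha_2^{-1}$ and truncating gives $y$. For the last claim, choose $y$ for $g_1=1$ and transport it by $\beta_g$, using Lemma \ref{covcut}(iii).
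\end{proof}

Add $G$-spins in the state $\chi_+$. For a basis configuration $s\in G^{\Z^2}$, label the cell $Lv+[0,L)^2$ by $s(Lv)$, and call the resulting function $\sigma$. Define the automorphism
\[
U_s=\alpha_\sigma\circ\prod_{\text{sides}}\Ad(u)\circ\prod_{\text{corners}}\Ad(y)
\]
of $\tilde\A$, where $u$ and $y$ are taken for the labels of the adjacent cells.

Let $U$ be the corresponding controlled automorphism of the whole system. Its first factor is generated by the terms $\sum_g|g\rangle\langle g|_{Lv}\otimes\beta_g(\Phi(x,r,t))$, where $Lv$ is the corner of the cell of $x$. Its other two factors consist of the gates $u$ and $y$, controlled by two and four $G$-spins. All these terms and gates are $G$-invariant. So $U$ is a symmetric LGA. It fixes the diagonal operators of the $G$-spins, and it maps $A\in\tilde\A$ to the function $s\mapsto U_s(A)$.

Let $z$ be a corner. On the ball $B_{50.1m}(z)$, only the gate $y$ at $z$ and the four adjacent gates $u$ act, and the automorphisms $\xi_i$ act trivially. By Lemmas \ref{lr} and \ref{junction}, $\psi_1U_s\approx\varphi_\times\Ad(y)\approx\psi_2$ on this ball. Every ball of radius $m/10$ lies in one of these balls. With $h_x=\alpha_2^{-1}(1-p_x)$, we conclude that
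\begin{equation}\label{locclose}
\psi_1U_s(h_x)\approx0\quad\text{uniformly in $x$ and $s$.}
\end{equation}

Call a family of automorphisms indexed by $L$ \emph{tame} if the following holds with $C$ and $F$ independent of $L$. For all $R\ge L$, each member and its inverse map the unit ball of the algebra of $B_R(x)$ to within $F(R)$ of the algebra of $B_{CR}(x)$. A fixed LGA is tame. So are circuits of range $O(L)$, and finite products of tame families.

The family $U$ is tame. Only its first factor needs an argument. Give each site an auxiliary $G$-spin, and consider the fixed LGA in which this spin controls the terms centred at that site. Conjugate it by the circuit that multiplies the auxiliary spins of each cell by the label of the cell. Then set all auxiliary spins equal to $1\in G$. The result is the first factor of $U$.

\subsection{Removing the relative phases}

By (\ref{locclose}), the original spins are now close to $\psi_2$ for each $s$. It remains to compare different values of $s$.

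Let $X$ be a unitary that permutes the basis of finitely many $G$-spins, and let $s'=Xs$. Then $X^*U(X)$ commutes with all diagonal operators, so it is a continuous function of $s$ with values in the unitaries of $\tilde\A$. Its value $Y(s',s)$ at $s$ depends only on $s$ and $s'$, and
\[
Y(s'',s')Y(s',s)=Y(s'',s),\quad \Ad(Y(s',s))U_s=U_{s'},\quad Y(gs',gs)=\beta_g(Y(s',s)).
\]
Put $c(s',s)=\psi_1(Y(s',s))$. This function is $G$-invariant.

Suppose that $s$ and $s'$ differ only at $x$. By tameness, up to an error $F(m)$, the unitary $Y=Y(s',s)$ is supported in $B_{CL}(x)$ and depends only on the spins there. Let $Q$ be the projection of Lemma \ref{close} for $\psi_1$ and this ball. By (\ref{locclose}) and Lemma \ref{close}, $\psi_1U_{s'}\approx\psi_2\approx\psi_1U_s$ on every ball of radius $O(L)$. Therefore
\[
|c(s',s)|^2\approx\psi_1(YQY^*)=\psi_1U_{s'}\bigl(U_s^{-1}(Q)\bigr)\approx\psi_1(Q)=1 .
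\]
So the GNS vector of $\psi_1$ is an approximate eigenvector of $Y$. It follows that $c(s'',s)\approx c(s'',s')c(s',s)$ whenever the three configurations differ at $O(L^2)$ sites.

Group the $G$-spins into square blocks whose side is a fixed multiple of $L$ larger than $CL$. Apply Lemma \ref{potential} to $(2\pi)^{-1}\arg c$. It gives functions $\vartheta_q$ of the spins in each $2\times2$ square $q$ of blocks, such that
\[
\partial\vartheta(s',s)=\sum_q\bigl(\vartheta_q(s')-\vartheta_q(s)\bigr)
\]
is exactly $G$-invariant, and $c\approx e^{2\pi i\partial\vartheta}$ for changes of a single spin. The diagonal circuit $D=\prod_q\Ad(e^{2\pi i\vartheta_q})$ maps $X$ to $Xe^{2\pi i\partial\vartheta(Xs,s)}$. So it commutes with $\beta$, and $\chi=\chi_+D$ is a cohomology state.

Consider the $G$-invariant state $\varphi_L=(\psi_1\otimes\chi_+)UD^{-1}$. By (\ref{locclose}), $\varphi_L(h_x)\approx0$. For a permutation $X$ of one $G$-spin,
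\[
\varphi_L(X)=\int c(Xs,s)\,e^{-2\pi i\partial\vartheta(Xs,s)}\,ds\approx1 ,
\]
where $ds$ is the uniform product measure. Hence all the projections that define $\psi_2\otimes\chi_+$ have expectation $\approx1$ in $\varphi_L$. The family $(\alpha_1\otimes\id)UD^{-1}$ is tame. By Proposition \ref{newton}, for large $L$ there is a symmetric LGA $\mu$ with $\varphi_L\mu=\psi_2\otimes\chi_+$. Thus
\[
(\psi_1\otimes\chi_+)\,U\,(D^{-1}\mu D)=\psi_2\otimes\chi .
\]
Since $D$ has finite range and commutes with $\beta$, the LGA $D^{-1}\mu D$ is symmetric. This proves (ii) and completes the proof of Theorem \ref{main}. \qed

\begin{proof}[Proof of Corollaries \ref{finite} and \ref{frac}]
The bound follows from Theorem \ref{main} and Lemma \ref{count}. The number $N_G$ is finite because a fusion category has finitely many tensor autoequivalences up to isomorphism, and its identity functor has finitely many monoidal automorphisms \cite{ENO05}. For Corollary \ref{frac}, put $\tau_g=w_2^g(w_1^g)^*$. By naturality, the two sides of (\ref{cocycle}) differ by the ratio of the two fractionalization phases.
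\end{proof}

\section{Example}\label{sec:ex}

Let $\cX$ be a unitary fusion category, and let $n$ be the number of simple objects of its Drinfeld centre $Z(\cX)$. We take the Levin--Wen model \cite{LW} on $\Z^2$ in the form used in \cite{BK1,BK2,NPW}. Each site carries the space $\bigoplus\Hom(a\otimes b,c\otimes e)$, summed over simple labels of its four half-edges. An edge projection requires two adjacent labels to match. A face projection inserts the weighted sum of all loops. Let $p_x$ be the product of the projections of the face to the upper right of $x$ and of its four edges. Let $\omega$ be the frustration-free ground state. The toric code phase is the case $\cX=\mathrm{Vec}_{\Z_2}$.

We use three known facts.
\begin{enumerate}
\item[(a)] The state $\omega$ satisfies Haag duality for cones with bounded spread, that is, the inclusion in Assumption \ref{any} for some $\ell$ \cite{OPR,NPW}.
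\item[(b)] Its sectors form a braided category equivalent to $Z(\cX)$ \cite{BK1,BK2}. The braiding of $Z(\cX)$ is non-degenerate \cite{Mu}.
\item[(c)] Let $\Sigma$ be a finite union of faces that is a connected surface with $k$ well separated boundary circles. Let $P^\Sigma$ be the product of its edge and face projections. The range of $P^\Sigma$ on the sites of $\Sigma$ is the string-net space
\[
\bigoplus_{a_1,\dots,a_k}\Hom_{Z(\cX)}(1,a_1\otimes\dots\otimes a_k)\otimes V_1(a_1)\otimes\dots\otimes V_k(a_k).
\]
The non-zero spaces $V_i(a)$ are inequivalent irreducible modules over the tube algebra of the $i$-th circle. This algebra acts through operators that commute with $P^\Sigma$ and are supported in a collar of that circle of fixed width \cite{KKR,Ki,BK1}.
\end{enumerate}

\begin{prop}
For large $\ell$, the Levin--Wen ground state satisfies Assumptions \ref{lto}--\ref{holes}.
\end{prop}

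\begin{proof}
Assumption \ref{any} is (a) and (b). If $A$ is supported in $\Sigma$ away from the collars, then $P^\Sigma AP^\Sigma$ commutes with all the tube algebras. By (c) and Schur's lemma, it preserves the labels $a_i$ and acts only on the $\Hom$ spaces.

For Assumption \ref{lto}, which is also the subject of \cite{QW}, let $D$ be star-shaped. Take the faces that meet the interior of $D^{(\ell/2)}$ and fill in any holes. This gives a disc $\Sigma$. It lies in $D^{(\ell/2+1)}$, because that set is star-shaped too. For $k=1$ only $a_1=1$ occurs in (c). So $A\in\A_D$ compresses to a scalar, which must be $\omega(A)$.

For Assumption \ref{holes}, the vectors $P_{D^c}A'\Omega$ with $A'$ local are dense in the range of $P_{D^c}$. Each of them is obtained from $\Omega$ by a local operator. Fix finitely many such vectors and finitely many local operators supported outside $D^{(\ell)}$. Let $\Sigma$ be a very large square, from which we remove a disc as above around each convex piece of $D$. The vectors lie in the range of $P^\Sigma$. Their label on the outer circle is that of $\Omega$, which is $1$ by the case $k=1$. With one hole, the remaining $\Hom$ space is one-dimensional. With two holes, it is $\Hom(1,a\otimes b)$, which is one-dimensional for $b=\bar a$ and zero otherwise. So the matrix elements of our operators between these vectors lie in a space of dimension $1$, respectively at most $n$. By density the same bounds hold on the whole range of $P_{D^c}$.
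\end{proof}

\appendix
\section{From local closeness to equivalence}\label{app:newton}

This appendix uses only Assumption \ref{lto}.

\begin{prop}\label{newton}
Let $\psi=\omega\alpha$ be $G$-invariant, where $\alpha$ is an LGA, and put $h_x=\alpha^{-1}(1-p_x)$. Let $\varphi_L=\omega\Gamma_L$ be $G$-invariant states, where the family $\Gamma_L$ is tame. Suppose that $\sup_x\varphi_L(h_x)\le F(L)$. Then for large $L$ there is a symmetric LGA $\mu$ with $\varphi_L\mu=\psi$.
\end{prop}

\begin{proof}
Put $e(\varphi)=\sup_x\varphi(h_x)^{1/2}$. Call a state $\varphi$ \emph{admissible at scale} $R\ge L$ if it is obtained from $\varphi_L$ by a symmetric circuit of range at most $R$. By tameness and Assumption \ref{lto}, such a state has the following property, with $C_1$ and $F$ independent of $L$, $R$ and $\varphi$. For each $x$ there is a projection $Q_x$, within $F(R)$ of $\A_{B_{C_1R}(x)}$, such that
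\begin{equation}\label{pure}
\varphi(Q_x)=1,\qquad \|Q_xAQ_x-\varphi(A)Q_x\|\le F(R)\|A\|\quad(A\in\A_{B_R(x)}).
\end{equation}
We write $O_*(t)$ for a quantity bounded by $R^pt+F(R)$, with $p$ and $F$ independent of $L$, $R$, $\varphi$ and the position.

\emph{Step 1: the first order difference.} Let $\varphi$ be admissible at scale $R$, and put $\varepsilon=e(\varphi)$. Define
\[
k_x=(h_x-\varphi(h_x))Q_x+Q_x(h_x-\varphi(h_x)).
\]
By (\ref{pure}), $\|k_x\|=O_*(\varepsilon)$. Also, $k_x$ and $h_x-\varphi(h_x)$ act in the same way on the GNS vector of $\varphi$, up to $F(R)$. So $|\varphi([h_x-k_x,A])|\le F(R)\|A\|$ for every $A\in\A$.

The dynamics $\tau_t$ of $\sum_xh_x$ is $2\pi$-periodic, preserves $\psi$, and is conjugate by $\alpha$ to a dynamics of finite range. Put
\[
\bar A=\frac1{2\pi}\int_0^{2\pi}\tau_t(A)\,dt,\qquad \mathcal I(A)=\frac1{2\pi}\int_0^{2\pi}(t-\pi)\tau_t(A)\,dt .
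\]
Then
\[
A-\bar A=i\sum_x[h_x,\mathcal I(A)],\qquad \psi([k,\mathcal I(A)])=-\psi([\mathcal I(k),A]).
\]
Since $\psi$ is the only state that vanishes on all $h_x$, both $\bar A-\psi(A)$ and its adjoint annihilate the GNS vector of $\psi$.

Let $\|A\|\le1$, with $A$ supported in a ball of radius $C'R$. The constant $C'$ is fixed in Step 3. The operators $\bar A$ and $\mathcal I(A)$ are within $F(R)$ of the algebra of the doubled ball. Let $Q$ be the projection of Lemma \ref{close} for that ball. Multiplying $\bar A-\psi(A)$ by $Q$ on either side gives an operator of norm at most $F(R)$. As $\varphi(1-Q)=O_*(\varepsilon^2)$, we get $\varphi(\bar A)-\psi(A)=O_*(\varepsilon^2)$. Lemma \ref{close} also gives $\|\varphi-\psi\|=O_*(\varepsilon)$ on balls of radius $O(R)$. Only the $x$ in such a ball contribute more than $F(R)$ in total to the sum above. Summing over these $x$, we find
\[
\varphi(A)-\psi(A)=i\sum_x\varphi([k_x,\mathcal I(A)])+O_*(\varepsilon^2)
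=-i\sum_x\psi([\mathcal I(k_x),A])+O_*(\varepsilon^2).
\]
Replace $\mathcal I(k_x)$ by its conditional expectation onto $\A_{B_{2C_1R}(x)}$, and let $K_x$ be the average of the result over $G$. The last formula holds for every $\beta_g(A)$, and both states are invariant. Therefore
\begin{equation}\label{lin}
\varphi(A)-\psi(A)=-i\sum_x\psi([K_x,A])+O_*(\varepsilon^2),\qquad \|K_x\|=O_*(\varepsilon).
\end{equation}

\emph{Step 2: the correction.} Sum the $K_x$ over squares of side $\lceil5C_1R\rceil$. Colour the squares periodically with four colours, so that sums of the same colour have disjoint supports. Exponentiating gives a symmetric circuit $\nu$ of depth four and range at most $cR$, where $c$ depends only on $C_1$. By Taylor's formula, $\nu(A)=A+i\sum_x[K_x,A]+O_*(\varepsilon^2)$. With (\ref{lin}), the state $\varphi'=\varphi\nu$ satisfies
\begin{equation}\label{second}
\|\varphi'-\psi\|=O_*(\varepsilon^2)\quad\text{on every ball of radius }C'R .
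\end{equation}

\emph{Step 3: quadratic improvement.} Put $b=c+2$ and $C'=C_1b$. The state $\varphi'$ is admissible at scale $bR$. Let $Q_x'$ be its projection from (\ref{pure}), and put $t^2=\varphi'(h_x)$. Then
\[
\varphi'(Q_x'h_x)=t^2,\qquad \psi(Q_x'h_x)=0,\qquad \|Q_x'h_x\|\le t+F(R).
\]
By (\ref{second}), $t^2\le O_*(\varepsilon^2)\,t+F(R)$. Hence $e(\varphi')=O_*(\varepsilon^2)$.

\emph{Step 4: iteration.} Start from $\varphi_L$ and apply the correction at the scales $R_i=b^iL$. We obtain circuits $\nu_i$ and errors $\varepsilon_i$ with
\[
\varepsilon_0\le F(L),\qquad \varepsilon_{i+1}\le R_i^p\varepsilon_i^2+F(R_i).
\]
For large $L$, induction gives $R_i^p\varepsilon_i\le\frac12b^{-p}$ for all $i$. For every $k$ we have
\[
R_{i+1}^k\varepsilon_{i+1}\le b^k(R_i^p\varepsilon_i)\,R_i^k\varepsilon_i+R_{i+1}^kF(R_i).
\]
Taking $k=p$ shows that $R_i^p\varepsilon_i\to0$. It then follows that $R_i^k\varepsilon_i\to0$ for all $k$.

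Run $\nu_i$ during a time interval of length $2^{-i-1}$, with a generator that vanishes at the ends of each layer. Its terms are invariant, have range $O(R_i)$, and have norms that decay rapidly in $R_i$. So the concatenation is a symmetric LGA $\mu$, and $\varphi_L\mu(h_x)=\lim_i\varphi_L\nu_0\cdots\nu_i(h_x)=0$ for all $x$. Hence $\varphi_L\mu=\psi$.
\end{proof}

\section{Diagonal circuits}\label{app:diag}

Let $\Xi$ be a finite free $G$-set. In our applications it is the set of configurations of a block of $G$-spins. Place a variable in $\Xi$ at each vertex of the square lattice. For $k=0,1,2$, let $C^k$ be the group of families that assign to each $k$-cell an $\R/\Z$-valued function of the variables at its vertices. The cellular coboundary makes $C^\bullet$ a complex of $G$-modules. For $\vartheta\in C^2$ and configurations $s,s'$ that differ at finitely many vertices, put $\partial\vartheta(s',s)=\sum_q(\vartheta_q(s')-\vartheta_q(s))$. Let $\cP=\partial C^2$.

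Fix $o\in\Xi$. We also write $o$ for the constant configuration, and $s_K$ for the configuration equal to $s$ on $K$ and to $o$ elsewhere. Let $\mathcal F_J$ be the group of functions on $\Xi^J$ that vanish when some variable equals $o$. By inclusion and exclusion, the functions of a finite set $V$ of variables form the direct sum $\bigoplus_{J\subset V}\mathcal F_J$. Hence $\cP\cong\prod_J\mathcal F_J$, where $J$ runs over the non-empty sets of vertices contained in a plaquette. The coordinates of $\phi\in\cP$ are
\begin{equation}\label{mob}
\phi_J(s)=\sum_{K\subset J}(-1)^{|J\setminus K|}\phi(s_K,o).
\end{equation}
In these coordinates, $G$ acts by integer matrices whose absolute row sums are bounded by an absolute constant. The same matrices act on the real-valued version of $\cP$.

\begin{lem}\label{potential}
Let $\phi(s',s)\in\R/\Z$ be a $G$-invariant function of pairs of configurations that agree outside some $3\times3$ square of vertices. Suppose that the following hold up to a small error $\delta$.
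\begin{enumerate}
\item[(i)] $\phi(s'',s)=\phi(s'',s')+\phi(s',s)$ if the three configurations agree outside such a square.
\item[(ii)] If $s,s'$ differ only at $v$, then $\phi(s',s)$ depends only on the variables in $B_1(v)$.
\end{enumerate}
Then some $G$-invariant element of $\cP$ is within $C\delta$ of $\phi$ on all changes of a single variable. The constant $C$ is absolute.
\end{lem}

\begin{proof}
Define $\phi_J$ by (\ref{mob}) for $J$ inside a $3\times3$ square. If $J$ is not contained in a plaquette, it has two vertices at distance $2$. Grouping the terms of (\ref{mob}) by these two vertices and using (i) and (ii), we get $\phi_J=O(\delta)$. The other coordinates define an element $\phi'\in\cP$. If $s,s'$ differ only at $v$, and $V=B_1(v)$, then
\[
\phi(s',s)=\phi(s'_V,o)-\phi(s_V,o)+O(\delta)=\phi'(s',s)+O(\delta).
\]
Since $\phi$ is invariant, the coordinates of $g\phi'-\phi'$ are $O(\delta)$. Lift them to small real numbers $z(g)$. The identity $z(gh)=z(g)+gz(h)$ holds modulo $\Z$. All its terms are small, so it holds in $\R$. Therefore $\phi'+|G|^{-1}\sum_hz(h)$ is invariant.
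\end{proof}

\begin{lem}\label{count}
There are at most $|H^3(G,U(1))|$ equivalence classes of cohomology states.
\end{lem}

\begin{proof}
We claim that the sequence
\[
0\to\R/\Z\to C^0\to C^1\to C^2\xrightarrow{\ \partial\ }\cP\to0
\]
is exact. As a complex of groups, $C^\bullet$ is the product over $J$ of the cochains with values in $\mathcal F_J$ on the cells that contain $J$. For $J=\emptyset$ this is the cochain complex of the plane. For $J\ne\emptyset$ these cells form an open disc. The cohomology is then $\mathcal F_J$ in degree two only, and it is given by summing over the plaquettes. This proves the claim.

Each $C^k$ is the module of all functions on a free $G$-set, so it has no higher group cohomology. Dimension shifting gives $\cP^G/\partial((C^2)^G)\cong H^3(G,\R/\Z)$.

Given finitely many cohomology states, group the spins into blocks larger than all their gates. Each circuit is then described by an element of $\cP^G$. Two circuits with the same class in $H^3(G,\R/\Z)$ differ by a circuit of invariant gates, so their states are equivalent.
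\end{proof}

\end{document}
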